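\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}

\begin{document}

\begin{center}
{\Large\bf Isomorphisms of anisotropic classical groups\\[2mm]
over fields of characteristic zero}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
{\bf Abstract.}
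\end{center}

Let $G$ and $H$ be adjoint absolutely simple algebraic groups over arbitrary fields $k$ and $k'$ of characteristic zero, with $G$ classical. We prove that every abstract isomorphism $G(k)\to H(k')$ is standard: it is the composition of a field isomorphism and an isomorphism of algebraic groups. For these groups this removes the isotropy assumption from the isomorphism theorem of Borel and Tits.

\section*{Introduction}

Let $G$ be an adjoint absolutely simple algebraic group over a field~$k$. The basic question in the theory of automorphisms of linear groups is whether the abstract group $G(k)$ determines $k$ and~$G$. In this paper we answer it for all classical groups in characteristic zero, including the anisotropic ones.

Automorphisms of Chevalley groups over fields were described by R.\,Steinberg~\cite{St} and J.\,Humphreys~\cite{Hu}. A.\,Borel and J.\,Tits~\cite{BT} settled the question for all isotropic groups over infinite fields. The theory was then carried over to rings. E.\,I.\,Bunina treated Chevalley groups of types $A_l,D_l,E_l$, $l\geqslant3$, over local rings without $1/2$ in~\cite{Bu1}, and Chevalley groups over commutative rings in~\cite{Bu2}. For recent results on non-split isotropic groups over rings see P.\,Gvozdevsky~\cite{Gv} and E.\,I.\,Bunina and D.\,H.\,Makadiya~\cite{BM}. All this work depends on root subgroups, and the proofs in \cite{Bu1}, \cite{Gv} begin with the theorem over the residue field.

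For anisotropic groups even the theorem over a field is missing. The problem is discussed in \cite{JWW}, \cite{We3} and is recorded as open in the introduction to~\cite{Gv}. There are answers for special fields: real closed~\cite{We1}, local~\cite{Pi} and global~\cite{Ma}. Over arbitrary fields the closest results are those of B.\,Weisfeiler~\cite{We2} on groups split by a quadratic extension, and the classical theorems on orthogonal and unitary groups of forms in sufficiently many variables (see \cite{Di}, \cite{HO}). They use subgroups of type~$A_1$, involutions, or transformations with a large fixed subspace. A general classical group need not have any of these. An example is the projective unitary group of a division algebra of odd prime degree.

We use instead the maps $\xi\mapsto(\xi+t)(1+t\xi)^{-1}$, $t\in k$, of the unitary group. All that an abstract isomorphism sees of such a map is that the image of $\xi$ commutes with~$\xi$. However, these maps satisfy so many relations that the resulting commutation conditions are overdetermined. We deduce that the images in $H$ of all transforms of a generic element generate a field of finite transcendence degree. The field isomorphism is then extracted from the derivations of this field.

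We do not treat positive characteristic, or the case where both groups are anisotropic and exceptional (trialitarian forms of $D_4$ count as exceptional). Isomorphisms between two special unitary or spinor groups are not covered in general either.

\section{Definitions and main theorems.}

All fields have characteristic zero, topological terms refer to the Zariski topology, and rank means absolute rank. Throughout, $G$ and $H$ are adjoint absolutely simple groups over $k$ and $k'$ respectively. We regard $H$ and its Lie algebra $\fh$ as sets of matrices by means of the adjoint representation. For $x\in H$ we write $\fh^x$ for the fixed space of $\Ad x$, extending scalars when necessary.

Let $(A,*)$ be a central simple algebra with involution of any kind over~$k$, in the sense of~\cite{KMRT}. The case $A=B\times B^{\mathrm{op}}$ with the exchange involution is allowed. Let $U$ be the identity component of the $k$-group $\{a\mid aa^*=1\}$. Its Lie algebra is $\fu=\{y\in A\mid y^*=-y\}$. The group $G$ is \emph{classical} if it is the quotient of such a group $U$ by its center. We then fix $(A,*)$ and the projection $\pi\colon U\to G$. By a theorem of Weil, all adjoint groups of types $A_l,B_l,C_l,D_l$ are classical, except the trialitarian forms of $D_4$ (see \cite[\S26]{KMRT}).

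A subgroup of $G(k)$ is called \emph{large} if it contains the image of $G_{sc}(k)$, where $G_{sc}$ is the simply connected cover. For classical $G$, a subgroup is called \emph{full} if it contains $\pi(U(k))$. Full subgroups are large.

{\bf Field isomorphisms.} An isomorphism $\sigma\colon k\to k'$ defines a $k'$-group ${}^\sigma G$ by base change, and an isomorphism $G(k)\to{}^\sigma G(k')$, also denoted by~$\sigma$. We use the same notation for field embeddings.

{\bf Algebraic isomorphisms.} These are the maps on points given by isomorphisms of algebraic groups. For split groups they account for the inner and graph automorphisms.

An isomorphism $\varphi\colon\Gamma\to\Gamma'$ between subgroups of $G(k)$ and $H(k')$ is \emph{standard} if there are an isomorphism $\sigma\colon k\to k'$ and an isomorphism of $k'$-groups $\psi\colon{}^\sigma G\to H$ such that $\varphi(g)=\psi(\sigma(g))$ for all $g\in\Gamma$.

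The main result is the following.

\begin{theorem}\label{main}
Let $G$ and $H$ be adjoint absolutely simple groups over fields $k$ and $k'$ of characteristic zero, and let $G$ be classical. Then every isomorphism $G(k)\to H(k')$ is standard.

If $G$ and $H$ have rank at least~$2$, then every isomorphism from a full subgroup of $G(k)$ onto a large subgroup of $H(k')$ is standard.
\end{theorem}

\begin{corollary}
Let $G$ and $H$ be as in Theorem~\ref{main}.

\emph{(1)} There is an exact sequence
$$
1\to\Aut_k(G)\to\Aut(G(k))\to\{\sigma\in\Aut(k)\mid {}^\sigma G\cong G\}\to1 .
$$

\emph{(2)} If the groups $G(k)$ and $H(k')$ are elementarily equivalent, then so are the fields $k$ and $k'$, and $G$ and $H$ have the same root system.
\end{corollary}

Almost all the work goes into the next statement.

\begin{theorem}\label{tech}
Let $G$ and $H$ be anisotropic of rank at least~$2$, with $G$ classical. Let $\varphi$ be an isomorphism from a full subgroup of $G(k)$ onto a large subgroup of $H(k')$. Then there are an algebraically closed field $\Omega\supseteq k'$, an embedding $\sigma\colon k\to\Omega$ and an isomorphism $\psi\colon{}^\sigma G\to H_\Omega$ such that $\varphi=\psi\sigma$ on $\pi(U(k))$.
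\end{theorem}

For isotropic groups we use a special case of \cite[Theorem~(A)]{BT}. Let $G^+$ be the normal subgroup of $G(k)$ generated by the $k$-points of the unipotent radicals of parabolic $k$-subgroups. It lies in every large subgroup.

\begin{theorem}[Borel--Tits]\label{bt}
If $G$ is isotropic, then every homomorphism $G^+\to H(k')$ with dense image has the form $\psi\sigma$, where $\sigma\colon k\to k'$ is an embedding and $\psi\colon{}^\sigma G\to H$ is an isomorphism.
\end{theorem}

Sections 2--6 contain the proof of Theorem~\ref{tech}.

\section{Centralizers and Cartan subalgebras.}

Connected linear groups in characteristic zero are unirational, so their rational points are dense \cite[\S18]{Bo}. Applying this to subgroups of $G_{sc}$, we see that a large subgroup $\Gamma$ meets every connected $k$-subgroup of $G$ in a dense subset. In particular $\Gamma$ and all its nontrivial normal subgroups are dense in~$G$.

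If $G$ is anisotropic, all elements of $G(k)$ are semisimple. We call an element \emph{regular} if it is semisimple and its connected centralizer is a torus. The element then lies in this torus.

\begin{lemma}\label{cent}
Let $G,H$ be anisotropic, of any rank, let $\varphi\colon\Gamma\to\Gamma'$ be an isomorphism of large subgroups, and let $g,g'\in\Gamma$.

\emph{(a)} The element $g$ is regular if and only if $\varphi(g)$ is regular.

\emph{(b)} If $g$ and $g'$ have the same connected centralizer, so do $\varphi(g)$ and $\varphi(g')$.

\emph{(c)} If $Z_G(g)\cap Z_G(g')$ is finite, then $\fh^{\varphi(g)}\cap\fh^{\varphi(g')}=0$.
\end{lemma}

\begin{proof}
For $E\subseteq\Gamma$, the closure of $Z_\Gamma(E)$ has identity component $Z_G(E)^0$. So the three properties say respectively that $Z_\Gamma(g)$ is virtually abelian, that $Z_\Gamma(g)$ and $Z_\Gamma(g')$ are commensurable, and that $Z_\Gamma(\{g,g'\})$ is finite. The same holds in~$\Gamma'$.
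\end{proof}

In the next two lemmas $H$ has rank $l\geqslant2$ and is taken over an algebraically closed field~$\Omega$. Let $T$ be a maximal torus with Lie algebra $\ft$ and root system~$\Phi$. For $\Psi\subseteq\Phi$ let $\fh_\Psi$ be the sum of the corresponding root spaces. Call $\Psi$ \emph{sum-free} if $\Psi=-\Psi$ and $\Psi$ contains no triple $\alpha,\beta,\alpha+\beta$. A vector is \emph{$T$-sparse} if it lies in $\ft+\fh_\Psi$ for some sum-free~$\Psi$.

\begin{lemma}\label{four}
Let $u,v\in T$ be regular and $x\in H$. Suppose that any two of the spaces
$$
\fh^{x},\quad \fh^{u^{-1}x},\quad \fh^{(uv)^{-1}x},\quad \fh^{v^{-1}x}
$$
have zero intersection, and that a subspace $Y\ne0$ of $\fh$ meets each of them in dimension at least $\frac12\dim Y$. Then $\fh^x$ contains a nonzero $T$-sparse vector.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_4$ be the four intersections. Then $Y=Y_1\oplus Y_3$, and $Y_2,Y_4$ are the graphs of isomorphisms $I_2,I_4\colon Y_1\to Y_3$ with $I_2-I_4$ injective. Let $y$ be an eigenvector of $I_2^{-1}I_4$. Its eigenvalue $\mu$ is not $0$ or~$1$. Put $y'=I_2y$, so that $y+y'\in Y_2$ and $y+\mu y'\in Y_4$.

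On $Y_1,\dots,Y_4$ the element $x$ acts as $1,u,uv,v$ respectively. Applying $x$ to the two sums gives
$$
(u-1)y=u(v-1)y',\qquad (v-1)y=\mu v(u-1)y'.
$$
Put $f(z)=(z-1)^2/z$. Comparing root components, we find that $y\in\ft+\fh_\Psi$, where
$$
\Psi=\{\alpha\in\Phi\mid f(\alpha(v))=\mu f(\alpha(u))\}=-\Psi .
$$
The numbers $f_1=f(z)$, $f_2=f(z')$, $f_3=f(zz')$ always satisfy
$$
f_1^2+f_2^2+f_3^2-2(f_1f_2+f_2f_3+f_3f_1)=f_1f_2f_3 .
$$
Suppose that $\alpha,\beta,\alpha+\beta\in\Psi$, and take $z=\alpha(u)$, $z'=\beta(u)$. Then the identity holds for $(\mu f_1,\mu f_2,\mu f_3)$ as well, whence $\mu^2(\mu-1)f_1f_2f_3=0$. This is impossible because $u$ is regular. So $\Psi$ is sum-free.
\end{proof}

\begin{lemma}\label{open}
Let $x\in H$ be regular. There is a nonempty open set $O$ of regular elements such that, for $z\in O$, the space $\fh^{zx}$ contains no nonzero $Z_H(z)^0$-sparse vector.
\end{lemma}

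\begin{proof}
Fix $T\ni x$ and a sum-free set $\Psi$. Put $\Psi'=\Phi\setminus\Psi$ and let $\pr\colon\fh\to\fh_{\Psi'}$ be the projection along $\ft+\fh_\Psi$. We first find $g\in H$ such that $\pr\Ad g$ is injective on~$\ft$.

Let $\mathfrak c\subseteq\ft$ be the common kernel of the roots in $\Psi'$, and let $\mathfrak m$ be its centralizer in $\fh$. Consider the product of root elements $g_0=\prod_{\alpha\in\Psi'}\exp(\varepsilon e_\alpha)$, in any order. It centralizes~$\mathfrak c$, and for $y\in\ft$
$$
\pr\Ad(g_0)y=-\varepsilon\sum_{\alpha\in\Psi'}\alpha(y)e_\alpha+O(\varepsilon^2).
$$
So we can fix $g_0$ such that the kernel of $\pr\Ad g_0$ on $\ft$ is exactly~$\mathfrak c$. If $\mathfrak c=0$, take $g=g_0$.

Otherwise choose a rational vector $y_0\in\mathfrak c$ with centralizer $\mathfrak m$. All roots with $\alpha(y_0)>0$ lie in $\Psi$, so no two of them have a root as their sum. Thus $y_0$ defines a parabolic subalgebra with abelian nilradical, and such a subalgebra is maximal. Therefore $\mathfrak c=\Omega y_0$, and after rescaling $y_0$ we have a decomposition $\fh=\mathfrak n^-\oplus\mathfrak m\oplus\mathfrak n^+$ into eigenspaces of $\operatorname{ad}y_0$ with eigenvalues $-1,0,1$. Since $\fh$ is simple, $[\mathfrak n^+,\mathfrak n^-]=\mathfrak m$.

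The space $\pr\Ad(g_0)\mathfrak m=\fh_{\Psi'}$ has dimension at least $2(l-1)$, while $\pr\Ad(g_0)\ft$ has dimension $l-1$. Hence there are $e^\pm\in\mathfrak n^\pm$ with $\pr\Ad(g_0)[e^+,e^-]\notin\pr\Ad(g_0)\ft$. For $g=g_0\exp(\varepsilon e^+)\exp(\varepsilon e^-)$ and $y\in\ft$ we have
$$
\pr\Ad(g)y=\pr\Ad(g_0)\bigl(y+\varepsilon^2[e^+,[e^-,y]]\bigr).
$$
At $y=y_0$ this equals $\varepsilon^2\pr\Ad(g_0)[e^+,e^-]$. Dividing this column of the matrix by $\varepsilon^2$ and then putting $\varepsilon=0$, we see that the map is injective for almost all~$\varepsilon$.

There are finitely many sets $\Psi$. So the regular elements $x'$ for which $\fh^{x'}$ has no nonzero $T$-sparse vector form a nonempty open set~$O'$. The map $H\times T\to H$, $(g,t)\mapsto tg^{-1}xg$, is dominant, since its differential at $(1,1)$ is surjective. Hence the pairs $(g,t)$ with $t$ regular and $tg^{-1}xg\in O'$ form a nonempty open set. Its image under $(g,t)\mapsto gtg^{-1}$ contains the required set~$O$.
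\end{proof}

\section{Fractional linear transformations.}

From here to the end of Section~6 we are in the situation of Theorem~\ref{tech}. Put $\rho=\varphi\pi\colon U(k)\to H(k')$. Since $\pi(U(k))$ is normal in $G(k)$, the image of $\rho$ is dense. It follows that every noncentral normal subgroup of $U(k)$ has dense image too. We call $a\in U(k)$ regular if $\pi(a)$ is. As $G$ has rank at least~$2$, a regular element has at least three distinct eigenvalues in each simple $A\otimes\overline k$-module. Therefore:

\smallskip
$(*)$ \emph{the value at a regular element of a nonconstant rational function over $k$ of degree at most $2$ is not central.}
\smallskip

Put $k^\circ=k\setminus\{0,\pm1\}$ and
$$
m_t=\begin{pmatrix}1&t\\t&1\end{pmatrix}\quad(t\in k^\circ),\qquad d(a)=\begin{pmatrix}a&0\\0&1\end{pmatrix}\quad(a\in U(k)).
$$
In the group $\GL_2(A)/k^*$ let $K$ be the subgroup of all $\diag(a,b)$ with $a,b\in U(k)$, and let $\Lambda$ be the subgroup generated by $K$ and all~$m_t$. Note that $m_t^{-1}=m_{-t}$. The \emph{length} of an element of $\Lambda$ is the least number of these generators needed to write it. The group $\Lambda$ acts on $U$ by birational transformations in the classical way:
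$$
\diag(a,b)(\xi)=a\xi b^{-1},\qquad m_t(\xi)=(\xi+t)(1+t\xi)^{-1}.
$$

\begin{lemma}\label{inv}
Let $a\in U(k)$ be regular and $t\in k^\circ$. Then $m_t(a)$ is defined, lies in $U(k)$, and has the same connected centralizer as~$a$.
\end{lemma}

\begin{proof}
Suppose that $a-\lambda$ is not invertible for some $\lambda\in k^\circ$. Since $a$ is semisimple, there is a nonzero idempotent $e\in k[a]$ with $ae=\lambda e$. Then $ae^*=\lambda^{-1}e^*$, so $ee^*=0$, and $z\mapsto ze+z^{-1}e^*+1-e-e^*$ is a cocharacter of~$U$. It is central because $G$ is anisotropic. Hence $e$ is central, $e+e^*=1$, and $a$ is central, a contradiction.

So $a+t$ and $1+ta$ are invertible, and $m_t(a)^*=m_t(a)^{-1}$. The map $m_t$ fixes $1$, so it preserves the identity component. Finally, $a$ and $m_t(a)$ generate the same subalgebra.
\end{proof}

Consider the graph whose vertices are the cosets $Kg$, $g\in\Lambda$, and in which the neighbors of $Kg$ are the cosets $Km_td(b)g$ with $t\in k^\circ$, $b\in U(k)$. It is connected, because $m_t$ commutes with $\diag(a,a)$. A representative $g$ of a vertex is called a \emph{frame}. Once the frame is fixed, we denote the neighbor $Km_td(b)g$ by the label $(t,b)$, and call $t$ its \emph{radius}. Neighbors are always taken together with a label. The \emph{angle} between $(s,b)$ and $(t,b')$ is $b'b^{-1}$. Replacing $g$ by $\diag(a_1,a_2)g$ replaces $(t,b)$ by $(t,a_2ba_1^{-1})$, and so conjugates the angles.

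Two radii $s,t$ are \emph{compatible} if $t\ne\pm s^{\pm1}$. Two neighbors of a vertex are \emph{in general position} if their radii are compatible and their angle is regular.

\begin{proposition}\label{block}
Let $s,t$ be compatible and let $a\in U(k)$ be regular. Put $u=m_{t/s}(a)$, $v=m_{st}(a)$ and $M=m_td(a)m_s$. For every $g\in\Lambda$ the vertices $q=Kg$ and $p=KMg$ have common neighbors $r_1,\dots,r_4$ with the following labels in the frames $g$ and $Mg$:
$$
\begin{array}{c|cccc}
 &r_1&r_2&r_3&r_4\\ \hline
\text{at }q&(s,1)&(t,u^{-1})&(s,u^{-1}v)&(t,v)\\
\text{at }p&(-t,1)&(-s,u^{-1})&(-t,(uv)^{-1})&(-s,v^{-1})
\end{array}
$$
The angles between $r_i$ and $r_j$, $i\neq j$, at $p$ and at $q$ are noncentral, and so are the angles between $p$ and $q$ at each~$r_i$.
\end{proposition}

\begin{proof}
In the commutative algebra $k[a]$ we have
$$
M=\begin{pmatrix}a+st&sa+t\\ta+s&sta+1\end{pmatrix},\qquad u=\frac{sa+t}{ta+s},\qquad v=\frac{a+st}{sta+1}.
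$$
Multiplying out gives
\begin{align}
M&=d(u)\,m_s\,d(a)\,m_t\,d(u^{-1}),\label{i1}\\
M&=\diag(ua,v^{-1}a)\,m_t\,d(a^{-1})\,m_s\,d(u^{-1}v),\notag\\
M&=\diag(a,v^{-1}a)\,m_s\,d(a^{-1})\,m_t\,d(v).\label{i3}
\end{align}
The table is read off from the four factorizations of $M$. The angles at the $r_i$ are $a^{\pm1}$. Those at $p$ and $q$ are $u$, $v$, $uv$, $u^{-1}v$ and their inverses. As functions of $a$ they are nonconstant, since the zero $-t/s$ of $u$ is neither a zero nor a pole of~$v$. Now apply~$(*)$.
\end{proof}

Identity \eqref{i1} is a version of Bianchi permutability; compare the Darboux butterflies of~\cite{TT}. We call the six vertices of Proposition~\ref{block} a \emph{block} with \emph{poles} $q,p$.

Let $e=(s,b)$ and $f=(t,b')$ be neighbors of $q$ in general position. In a frame where $b=1$ we can solve $u^{-1}=b'$ for~$a$. So $e$ and $f$ are the vertices $r_1$ and $r_2$ of a block. One checks that $v=m_\theta(u^{-1})$ with $\theta$ as below. Hence in the original frame the vertex $r_4$ of this block is
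$$
f^e=\bigl(t,\ m_\theta(b'b^{-1})\,b\bigr),\qquad \theta=\theta(s,t)=\frac{s(t^2-1)}{t(1-s^2)}\in k^\circ .
$$

Call a set $Z$ of vertices \emph{saturated} if it contains every vertex that has two neighbors in $Z$ with a noncentral angle between them. If a saturated set contains both poles of a block, or two of its vertices $r_i$, then it contains the whole block. In particular:

\smallskip
$(**)$ \emph{a saturated set that contains two of $e,f,f^e$ contains the third.}

\begin{lemma}\label{star}
A saturated set $Z$ that contains a vertex $q$ and all its neighbors contains all vertices.
\end{lemma}

\begin{proof}
Let $r=Km_sg$ be a neighbor of $q=Kg$. If $t$ is compatible with $s$ and $a$ is regular, then the neighbor $(t,a)$ of $r$ is the second pole of a block with pole $q$, so it lies in~$Z$.

Let $e=(s',b)$ be any neighbor of~$r$. Choose $t$ compatible with $s$ and $s'$. Choose $a\in U(k)$ such that $a$, $ab^{-1}$ and $m_{\theta(s',t)}(ab^{-1})b$ are regular; these are nonempty open conditions. Then $f=(t,a)$ and $f^e$ lie in $Z$, hence so does~$e$. Thus $Z$ contains $r$ and all its neighbors, and we conclude by connectedness.
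\end{proof}

\begin{lemma}\label{escape}
Let $Z_1,\dots,Z_n$ be proper saturated sets containing~$q$. Then some neighbor of $q$ lies outside $Z_i$ for at least $\sqrt{n/2}$ indices~$i$.
\end{lemma}

\begin{proof}
For a neighbor $e$ of $q$ put $I(e)=\{i\mid e\notin Z_i\}$, and let $h=\max_e|I(e)|$. By Lemma~\ref{star} these sets cover $\{1,\dots,n\}$. Take a minimal subcover $I(e_1),\dots,I(e_m)$. Then $m\geqslant n/h$, and each $I(e_j)$ contains an index $i_j$ that lies in no other member of the subcover.

Choose $f_0=(t,b)$ with $t$ compatible with the radii of all $e_j$, and put $f_j=f_{j-1}^{\,e_j}$. Each step is birational in $b$. So for $b$ in a nonempty open set all the pairs $e_j,f_{j-1}$ are in general position.

Suppose that $i_j\notin I(f_0)$. By $(**)$, the set $Z_{i_j}$ contains $f_0,\dots,f_{j-1}$, does not contain $f_j$, and then contains none of $f_{j+1},\dots,f_m$. Thus $h\geqslant|I(f_m)|\geqslant m-h$, and $2h^2\geqslant n$.
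\end{proof}

\begin{lemma}\label{loop}
Let $\theta\ne0,\pm1$ be rational. There is a noncentral $z\in U(k)$ such that $\diag(z,z^{-1})$ is a product of four $K$-conjugates of $m_\theta^{\pm1}$.
\end{lemma}

\begin{proof}
Let $a$ be regular. Identity \eqref{i3} does not involve $u$, and it remains true for $s=t=\theta$, with $v=m_{\theta^2}(a)$. On both sides move the factors from $K$ to the right. Each side becomes a product of two $K$-conjugates of $m_\theta$, followed by $d(a)$ on the left side and by $\diag(v,av^{-1})$ on the right side. So we can take $z=av^{-1}$, which is noncentral by~$(*)$.
\end{proof}

Put $J=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. For $\lambda\in k^*$ and $y\in\fu$ let
$$
h(\lambda)=J\left(\begin{smallmatrix}\lambda&0\\0&1\end{smallmatrix}\right)J^{-1},\quad
n^+(y)=J\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)J^{-1},\quad
n^-(y)=J\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)J^{-1}.
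$$
These elements form abelian groups $S$, $N^+$, $N^-$. Conjugation by $h(\lambda)$ sends $n^\pm(y)$ to $n^\pm(\lambda^{\pm1}y)$. The element $\Delta(a)=\diag(a,a)$ centralizes $S$ and conjugates $n^\pm(y)$ to $n^\pm(aya^{-1})$.

\begin{lemma}\label{unip}
The groups $S$ and $N^\pm$ lie in $\Lambda$ and consist of elements of bounded length. The subgroup $\Lambda_0$ generated by them contains $d(b)$ for all $b$ in a noncentral normal subgroup of~$U(k)$.
\end{lemma}

\begin{proof}
For $S$ use $m_t=h\bigl(\frac{1+t}{1-t}\bigr)$. Let $a$ be regular and $g=\diag(1,m_t(a))\,m_t\,d(a)$. A computation gives
$$
J^{-1}gJ=\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}a+t&0\\0&\frac{(1-t^2)a}{1+ta}\end{pmatrix},\qquad y=\frac{t(a-a^{-1})}{1-t^2}.
$$
Hence $gh(\lambda)g^{-1}h(\lambda)^{-1}=n^+((1-\lambda)y)$, and $n^+(ky)\subseteq\Lambda$. The elements $a-a^{-1}$ span $\fu$: the regular $a$ are dense in $U$, and the map $a\mapsto a-a^{-1}$ has surjective differential at~$1$. So $\fu$ has a basis $y_1,\dots,y_m$ with $n^+(y_i)\in\Lambda$. Every element of $N^+$ is a product of at most $m$ conjugates of the $n^+(y_i)$ by elements of~$S$. Conjugation by $\diag(1,-1)$ preserves the set of generators of $\Lambda$ and exchanges $N^+$ and~$N^-$. This proves the first assertion.

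If $a\in U(k)$ and $1+a$ is invertible, then
$$
d(a)=n^-(y)\cdot J\diag\bigl(\alpha,(\alpha^*)^{-1}\bigr)J^{-1}\cdot n^+(y),\qquad \alpha=\frac{a+1}2,\quad y=\frac{a-1}{a+1}.
$$
The middle factor normalizes $S$ and $N^\pm$, so $d(a)$ normalizes $\Lambda_0$. Such elements $a$ generate $U(k)$, and $\Delta(U(k))$ also normalizes~$\Lambda_0$. Therefore $\Lambda_0$ is normal in~$\Lambda$. It contains the element $\diag(z,z^{-1})$ of Lemma~\ref{loop}, and hence all $d(zbz^{-1}b^{-1})$, $b\in U(k)$. These commutators are not all central, since $\pi(z)\neq1$.
\end{proof}

\section{The images of a generic element.}

An \emph{extension} of $\varphi$ consists of fields $L\supseteq k$ and $L'\supseteq k'$ over which $G$ and $H$ remain anisotropic, and an isomorphism extending $\varphi$ from a full subgroup of $G(L)$ onto a large subgroup of $H(L')$. We keep the letter $\rho$ for the resulting map $U(L)\to H(L')$. An ultraproduct of extensions is an extension. Indeed, anisotropy means that the Lie algebra has no nonzero nilpotent elements, which is a first-order condition, and fullness and largeness are clearly preserved.

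A \emph{generic point over $k$} is an extension together with an element $\eta\in U(L)$ that lies in no proper closed $k$-subvariety of~$U$. Generic points exist: take the ultrapower along an ultrafilter on $U(k)$ containing all nonempty open sets. If $\eta$ is generic and $g\in\Lambda$, then $g\eta$ is defined and generic. Put
$$
x_g=\rho(g\eta)\in H(L'),
$$
and let $F(\eta)$ be the field generated over $k'$ by the entries of all the matrices~$x_g$. We have
\begin{equation}\label{equiv}
x_{\diag(a,b)g}=\rho(a)\,x_g\,\rho(b)^{-1}.
\end{equation}

Let $\Omega$ be an algebraic closure of $F(\eta)$, and $\cD=\Der_{k'}(F(\eta),\Omega)$. For $\partial\in\cD$ put $c_g(\partial)=x_g^{-1}\partial x_g\in\fh\otimes\Omega$. By \eqref{equiv}, the set of vertices $Z(\partial)=\{Kg\mid c_g(\partial)=0\}$ is well defined.

\begin{lemma}\label{zero}
\emph{(a)} If the neighbor $(t,b)$ of $Kg$ lies in $Z(\partial)$, then $c_g(\partial)\in\fh^{\rho(b)x_g}$.

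\emph{(b)} If $b,b'\in U(k)$ and $b'b^{-1}$ is noncentral, then $\fh^{\rho(b)x_g}\cap\fh^{\rho(b')x_g}=0$.

Consequently $Z(\partial)$ is saturated.
\end{lemma}

\begin{proof}
Put $\xi=b\cdot g\eta$ and $x=\rho(\xi)=\rho(b)x_g$.

(a) The matrix $x'=\rho(m_t(\xi))$ commutes with $x$, and $\partial x'=0$. So $x'$ commutes with $x^{-1}\partial x=c_g(\partial)$. By Lemmas \ref{inv} and~\ref{cent}(b), applied over $L$, we have $\fh^{x'}=\fh^x$.

(b) Put $z=\pi(b'b^{-1})\ne1$. A maximal torus of $G$ acts faithfully on the conjugacy class of $z$, because this class generates~$G$. A faithful action of a torus on an irreducible variety is generically free. Hence some maximal torus meets $Z_G(z)$ trivially. The finiteness of $Z_G(\pi(\xi))\cap Z_G(z)$ is therefore a nonempty open condition on $\xi$, defined over~$k$. It holds for our generic $\xi$, and Lemma~\ref{cent}(c) applies.
\end{proof}

By Lemmas \ref{zero} and~\ref{star}, a derivation that kills all $x_g$ with $g$ of length at most $2$ is zero. So $F(\eta)$ is algebraic over the field generated by $k'$ and the entries of these~$x_g$. The next proposition is the key step.

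\begin{proposition}\label{finite}
The field $F(\eta)$ has finite transcendence degree over~$k'$.
\end{proposition}

\begin{proof}
For a finite set $\Sigma$ of vertices and a vertex $p$ put
$$
\cD_\Sigma=\{\partial\mid\Sigma\subseteq Z(\partial)\},\qquad \dim(p\mid\Sigma)=\dim\bigl(\cD_\Sigma/\cD_{\Sigma\cup\{p\}}\bigr).
$$
If $p=Kg$, this number equals $\dim c_g(\cD_\Sigma)$. So it is at most $\dim H$ and does not increase as $\Sigma$ grows. Put
$$
\delta(q)=\min_\Sigma\ \max_{p\text{ a neighbor of }q}\dim(p\mid\Sigma),\qquad\delta=\max_q\delta(q).
$$
If $\delta=0$, then $\cD_\Sigma=0$ for some finite $\Sigma$ by Lemma~\ref{star}, so $\dim\cD<\infty$, as required. Suppose that $\delta>0$.

Call a set $E$ of vertices \emph{wide} if for every finite $\Sigma$ there is $p\in E$ with $\dim(p\mid\Sigma)\geqslant\delta$. If a finite union is wide, one of its terms is wide. Wideness also passes from $E$ to $E'$ in the following situation: there is a finite set $\Sigma_1$ such that for each $p\in E$ there is $p'\in E'$ for which every saturated set containing $\Sigma_1\cup\{p'\}$ contains~$p$. Indeed, then $\dim(p'\mid\Sigma)\geqslant\dim(p\mid\Sigma\cup\Sigma_1)$.

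\smallskip
{\bf Claim.} \emph{Suppose that the neighbors of a vertex form a wide set, and fix a frame at this vertex. Let $t\in\{2,3\}$ and let $O\subseteq H_\Omega$ be open and nonempty. Then $\{(t,b)\mid\rho(b)\in O\}$ is wide.}
\smallskip

By density and quasi-compactness there is a finite set $C\subseteq U(k)$ such that for each $b\in U(k)$ some $cb^{-1}$, $c\in C$, is regular. Every radius is compatible with $2$ or with~$3$. So every neighbor $e$ is in general position with some $f\in\Sigma_1=\{2,3\}\times C$. Passing from $e$ to $f^e$ and using $(**)$, we see that the neighbors of one of the radii $2,3$ form a wide set. Repeating the argument gives the same for the other radius.

Call an ultrafilter $\cU$ on $U(k)$ wide if $\{t\}\times B$ is wide for all $B\in\cU$. By the above, such ultrafilters exist. Let $W_\cU$ be the least closed subset of $H_\Omega$ whose preimage under $\rho$ belongs to~$\cU$. Let $W\neq\varnothing$ be the closure of the union of the $W_\cU$ over all wide~$\cU$. It suffices to prove that $W=H_\Omega$. For then $O$ meets some $W_\cU$, and so $\rho^{-1}(O)\in\cU$.

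Let $s=5-t$ and $\theta=\theta(s,t)$. The $K$-conjugates of $m_\theta^{\pm1}$ act on $U$ by the maps $b\mapsto m_\theta^{\pm1}(bc^{-1})c$, $c\in U(k)$. Apply $(**)$ with $e=(s,c)$. It shows that such a map carries a wide ultrafilter to a wide one, provided that the ultrafilter contains the set of $b$ with $bc^{-1}$ regular. Write $\kappa_0=\diag(z,z^{-1})$ as a product of four such maps, by Lemma~\ref{loop}. Let $B_0\subseteq U(k)$ be the nonempty open set on which the regularity condition holds at all four steps. Then for $\kappa\in K$ and wide $\cU$, the ultrafilter $\kappa\kappa_0\kappa^{-1}\cU$ is wide whenever $\kappa B_0\in\cU$.

Fix $\cU$, and a point $b_0$ of the least closed subset of $U(k)$ that belongs to~$\cU$. If $\kappa^{-1}b_0\in B_0$, then $\kappa B_0\in\cU$. This is a nonempty open condition on $\kappa$, viewed as an element of $U(k)\times U(k)$. Finitely many translates of this open set cover $U(k)\times U(k)$, so its image in $H\times H$ is dense.

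Let $H\times H$ act on $H$ by two-sided translations. We have shown that a dense set of conjugates of $(\rho(z),\rho(z)^{-1})$ map $W_\cU$ into $W$. Hence all conjugates do, and they map $W$ into itself. An automorphism of a variety that maps a closed set into itself maps it onto itself. Since $\rho(z)\neq1$, these conjugates generate $H\times H$. So $W=H_\Omega$, and the Claim is proved.

\smallskip
Choose $q$ with $\delta(q)=\delta$, and a finite $\Sigma\ni q$ such that $\dim(r\mid\Sigma)\leqslant\delta$ for all neighbors $r$ of~$q$. The neighbors of $q$ form a wide set. By the Claim, there is a neighbor $r_1$ of radius $2$ with $\dim(r_1\mid\Sigma)=\delta$. Choose the frame $g$ at $q$ so that $r_1=(2,1)$.

By the Claim and Lemma~\ref{cent}(a), the neighbors $(3,b)$ of $q$ with $b$ regular form a wide set. Each of them lies in a block with $q$ and $r_1$, whose second pole is a neighbor of~$r_1$. A saturated set containing both poles contains the block. Hence the neighbors of $r_1$ form a wide set.

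Apply the Claim at $r_1$, with the frame $m_2g$ and the open set that Lemma~\ref{open} gives for $x_{m_2g}$. We get a regular $a\in U(k)$ with the following properties. If $M=m_3d(a)m_2$, $p=KMg$ and $T=Z_H(\rho(a))^0$, then
$$
\dim(p\mid\Sigma\cup\{r_1\})\geqslant\delta,
$$
and the space $\fh^{\rho(a)x_{m_2g}}$ has no nonzero $T$-sparse vector. By Lemmas \ref{inv} and~\ref{cent}(b) this space equals $\fh^x$, where $x=x_{Mg}$.

Consider the block $q,p,r_1,\dots,r_4$ of Proposition~\ref{block}, and put $Y=c_{Mg}(\cD_\Sigma)$. Since $q\in\Sigma$, we have $\cD_{\Sigma\cup\{p\}}\subseteq\cD_{\Sigma\cup\{r_1\}}$. Thus
$$
\dim Y=\dim(r_1\mid\Sigma)+\dim(p\mid\Sigma\cup\{r_1\})\geqslant2\delta .
$$
The subspaces $c_{Mg}(\cD_{\Sigma\cup\{r_i\}})$ have codimension at most $\delta$ in~$Y$. By Lemma~\ref{zero}(a) they lie respectively in
$$
\fh^x,\quad\fh^{\rho(u)^{-1}x},\quad\fh^{\rho(uv)^{-1}x},\quad\fh^{\rho(v)^{-1}x}.
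$$
Any two of these spaces have zero intersection by Lemma~\ref{zero}(b). The elements $\rho(u),\rho(v)$ are regular and lie in $T$ by Lemma~\ref{cent}. So Lemma~\ref{four} gives a nonzero $T$-sparse vector in $\fh^x$, a contradiction.
\end{proof}

\section{Replacing the initial isomorphism by an extension.}

It is enough to prove Theorem~\ref{tech} for some extension of~$\varphi$. Passing to an ultrapower, we assume that $k$ is uncountable.

The transcendence degrees in Proposition~\ref{finite} are bounded, over all extensions of $\varphi$ taken as the base and all generic points over them. Otherwise take an ultraproduct of bases and generic points for which the degrees tend to infinity. The result is a generic point over the ultraproduct of the bases. Its transcendence degree is infinite, because the algebraically independent entries can be taken from matrices $x_g$ with $g$ of length at most~$2$. This contradicts Proposition~\ref{finite}.

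Let $\nu$ be the maximum of these degrees. We replace $\varphi$ by an extension over which it is attained. A generic point $\eta$ over $k$ is called \emph{maximal} if $F(\eta)$ has transcendence degree $\nu$ over~$k'$. Since $F(g\eta)=F(\eta)$, the group $\Lambda$ preserves maximality.

\begin{lemma}\label{degree}
For every $\ell$ there is a number $R$ with the following property. Let $f_0,\dots,f_\nu$ be entries of matrices $x_g$ with $g$ of length at most $\ell$, regarded as functions of~$\eta$. Then there is a nonzero polynomial $P$ over $k'$ of degree at most $R$ such that $P(f_0(\eta),\dots,f_\nu(\eta))=0$ for all generic points $\eta$ over~$k$.
\end{lemma}

\begin{proof}
Suppose that for each $n$ some tuple $f^{(n)}$ violates the assertion with $R=n$. Take a nonprincipal ultrapower of $\varphi$, with fields $k_1,k_1'$. Since the lengths are bounded, the $f^{(n)}$ define a tuple $f$ of the same kind over~$k_1$.

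Let $P=(P_n)$ be a nonzero polynomial over $k_1'$. For almost all $n$ there is a generic point $\eta_n$ with $P_n(f^{(n)}(\eta_n))\ne0$. Their ultraproduct is a generic point $\eta_P$ over $k_1$ with $P(f(\eta_P))\ne0$.

On the set of nonzero polynomials choose an ultrafilter that contains, for each $Q$, the set of multiples of~$Q$. The ultraproduct of the $\eta_P$ is a generic point over $k_1$ at which the $\nu+1$ components of $f$ are algebraically independent over~$k_1'$. This contradicts the definition of~$\nu$.
\end{proof}

From now on $\Sigma$ denotes a finite subset of $\Lambda$, and $x_\Sigma$ is the family of all entries of the $x_g$, $g\in\Sigma$. Let $\mathfrak p_\Sigma(\eta)$ be the ideal of polynomial relations of $x_\Sigma$ over~$k'$. Let $\mathcal P_\Sigma$ be the set of these ideals for all maximal~$\eta$.

\begin{proposition}\label{bounded}
For every $\ell$ there is a number $C$ with the following property. If $\Sigma$ has at most $\ell$ elements, each of length at most $\ell$, then $|\mathcal P_\Sigma|\leqslant C$. Moreover, there is a subfield $k_\Sigma\subseteq k'$ of transcendence degree at most $C$ over $\mathbb Q$ such that, for every maximal $\eta$, the family $x_\Sigma$ has the same transcendence degree over $k_\Sigma$ as over~$k'$.
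\end{proposition}

\begin{proof}
Here ``bounded'' means bounded in terms of~$\ell$. Call a maximal point \emph{$\Sigma$-complete} if $x_\Sigma$ has transcendence degree $\nu$ over~$k'$.

First consider only $\Sigma$-complete points. Apply Lemma~\ref{degree} to each set of $\nu+1$ entries. We get a bounded number of equations of bounded degree. They define a variety of dimension at most $\nu$, which has a bounded number of irreducible components by B\'ezout's theorem. For a $\Sigma$-complete point, $\mathfrak p_\Sigma(\eta)$ is the ideal of one of these components. Over the field generated by the coefficients of the equations, $x_\Sigma$ has transcendence degree at most~$\nu$. So both assertions hold for $\Sigma$-complete points.

Now take $n$ maximal points with distinct ideals $\mathfrak p_\Sigma$. Add $1$ to $\Sigma$. For each of the points that is not complete, choose a nonzero derivation $\partial$ killing~$x_\Sigma$. The sets $Z(\partial)$ are proper, saturated, and contain the vertex~$K$. By Lemma~\ref{escape} we can add one element $m_td(b)$ so that at least $\sqrt{n/2}$ of the $n$ points either were already complete or gain transcendence degree. Keep these points, and perform this step $\nu$ times in all.

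We obtain a set $\Sigma'\supseteq\Sigma$ of bounded size and length for which at least $n_\nu$ of the points are complete, where $n_0=n$ and $n_{j+1}=\sqrt{n_j/2}$. Their ideals $\mathfrak p_{\Sigma'}$ are distinct. Hence $n_\nu$ is bounded, and so is~$n$.

Finally, for each ideal in $\mathcal P_\Sigma$ choose a point realizing it, and a set $\Sigma'$ as above for which this point is complete. We have found a subfield $k_1$ of bounded transcendence degree such that $k_1(x_{\Sigma'})$ and $k'$ are algebraically disjoint over~$k_1$. This property passes to subfamilies and to larger subfields of~$k'$. The compositum of these fields $k_1$ is the required~$k_\Sigma$.
\end{proof}

\begin{proposition}\label{homog}
There are a field $F\supseteq k'$, a family $(x_g)_{g\in\Lambda}$ in $H(F)$, and a finite set $\Sigma_0\ni1$ such that for every $\gamma\in\Lambda$:

\emph{(a)} for each finite $\Sigma$, the ideal of relations of $(x_{g\gamma})_{g\in\Sigma}$ belongs to $\mathcal P_\Sigma$;

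\emph{(b)} $F$ is algebraic over $k'(x_{\Sigma_0\gamma})$.
\end{proposition}

\begin{proof}
The inverse limit $\mathcal P$ of the finite sets $\mathcal P_\Sigma$ is compact and nonempty. A point of $\mathcal P$ is a prime ideal. It defines a family $(x_g)$ whose entries generate a field of transcendence degree at most $\nu$ over~$k'$. The shifts $(x_g)\mapsto(x_{g\gamma})$ preserve $\mathcal P$ and do not change this field.

Choose a point of $\mathcal P$ whose field $F$ has the least transcendence degree~$\nu_0$. The condition that $x_\Sigma$ has transcendence degree at least $\nu_0$ defines an open subset of~$\mathcal P$. These subsets increase with $\Sigma$ and cover $\mathcal P$. So the condition holds on all of $\mathcal P$ for some $\Sigma_0\ni1$. Applying it to the shifts of the chosen point gives~(b).
\end{proof}

\section{Derivations and the field embedding.}

Fix the family of Proposition~\ref{homog}. By (a) it satisfies~\eqref{equiv}. Let $k_0\subseteq k'$ be a subfield of finite transcendence degree over $\mathbb Q$ that contains $k_{\Sigma_0}$ and over which the matrix group $H$ is defined. A subfield of $k'$ is called \emph{small} if it contains $k_0$ and has finite transcendence degree. The letter $D$ denotes an element of $\Der_{k_0}(k',k')$.

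For $\gamma\in\Lambda$, the derivation $D$ has a unique extension $D_\gamma\colon F\to F$ that kills $x_{\Sigma_0\gamma}$. Indeed, by Propositions \ref{bounded} and~\ref{homog}, a transcendence basis of $k_0(x_{\Sigma_0\gamma})$ over $k_0$ is a transcendence basis of $F$ over~$k'$.

Let $\mathcal V$ be the $k'$-space of all functions $\Lambda\to\Der_{k'}(F,F)$, with the action $(gw)(\gamma)=w(g^{-1}\gamma)$. Define $w_D(g)\in\mathcal V$ by
$$
w_D(g)(\gamma)=D_{g^{-1}\gamma}-D_\gamma .
$$
This expression is $k'$-linear in $D$, and $w_D(gg')=w_D(g)+g\,w_D(g')$. Consequently
\begin{equation}\label{conj}
w_D(gbg^{-1})=g\,w_D(b)+(1-gbg^{-1})\,w_D(g).
\end{equation}

Put $k_g=k_{\Sigma_0\cup\Sigma_0g^{-1}}$. If $D$ kills $k_g$, then for each $\gamma$ it has an extension that kills both $x_{\Sigma_0\gamma}$ and $x_{\Sigma_0g^{-1}\gamma}$. So in this case $w_D(g)=0$.

For a small field $k_1$ let $V_g(k_1)=\{w_D(g)\mid D(k_1)=0\}$. By the last remark and Proposition~\ref{bounded}, the dimension of this space is bounded in terms of the length of~$g$. For a subgroup $B\subseteq\Lambda$ put $V_B(k_1)=\sum_{g\in B}V_g(k_1)$. The next lemma is a linear analogue of the recovery of an algebraic group from generic data, as in Weil's group chunk theorem and Hrushovski's group configuration (see~\cite{Pil}).

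\begin{lemma}\label{chunk}
Let $B$ be one of $S,N^+,N^-$. For all sufficiently large small fields $k_1$, the space $V_B(k_1)$ is finite-dimensional and does not depend on~$k_1$.
\end{lemma}

\begin{proof}
The spaces decrease as $k_1$ grows, so it suffices to find one of finite dimension. By Lemma~\ref{unip} the number $\max_{g\in B}\dim V_g(k_1)$ is finite. Choose $k_1$ for which it takes its least value~$m$.

Let $b_1,\dots,b_j\in B$, and let $k_2$ be a small field containing $k_1$ and all $k_{b_i}$. Choose $g\in B$ with $\dim V_g(k_2)=m$. Then $V_g(k_2)=V_g(k_1)$. For $b=b_i$ the space $V_{bg}(k_2)=bV_g(k_2)$ also has dimension $m$, so it equals $V_{bg}(k_1)$. Hence for every $D$ killing $k_1$
$$
w_D(b^{-1})=w_D(g)-b^{-1}w_D(bg)\in V_g(k_1).
$$
Thus the spaces $V_{b_i^{-1}}(k_1)$ together span a space of dimension at most~$m$. As the $b_i$ were arbitrary, $\dim V_B(k_1)\leqslant m$.
\end{proof}

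Enlarge $k_0$ so that the conclusion holds for all small fields, and denote the three spaces by $V_S$, $V_+$, $V_-$. Let $B$ be one of the three groups, and suppose that $g$ normalizes~$B$. The corresponding space is spanned by the $w_D(b)$ with $b\in B$ and $D(k_g)=0$. For such $D$, formula \eqref{conj} reads $w_D(gbg^{-1})=g\,w_D(b)$. So $g$ preserves this space, and acts trivially on it if $g$ centralizes~$B$.

Let $W$ be the space of all $w\in\mathcal V$ that are fixed by $S$ and satisfy
$$
\beta^\pm_w(y):=(n^\pm(y)-1)\,w\in V_\pm\qquad\text{for all }y\in\fu .
$$
By \eqref{conj} and the preceding paragraph, $W$ contains $w_D(g)$ for all $g\in S\cup\Delta(U(k))$. In particular $V_S\subseteq W$. We let $U(k)$ act on $W$ and $V_\pm$ through $\Delta$, on $\fu$ by conjugation, and on $\fh$ by $\Ad\rho$. Since $N^\pm$ acts trivially on $V_\pm$, the maps $\beta_w^\pm$ are additive. Moreover,
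\begin{equation}\label{beta}
h(\lambda^{\pm1})\beta^\pm_w(y)=\beta^\pm_w(\lambda y),\qquad \Delta(a)\beta^\pm_w(y)=\beta^\pm_{\Delta(a)w}(aya^{-1}).
\end{equation}

\begin{lemma}\label{field}
The operators $h(\lambda^{\pm1})$ make $V_\pm$ a vector space over~$k$, and the maps $\beta_w^\pm$ are $k$-linear. After extension of scalars from $k'$ to its algebraic closure $\Omega$, every composition factor of the $U(k)$-module $\Hom_k(\fu,V_\pm)$ occurs in $\End_k(\fu)\otimes_{k,\sigma}\Omega$ for some embedding $\sigma\colon k\to\Omega$.
\end{lemma}

\begin{proof}
We treat $V_+$; the other case is the same. Let $y_1,\dots,y_m$ be a basis of~$\fu$. To span $V_+$ it suffices to use derivations $D$ that kill all $k_{n^+(y_i)}$. The map $w_D$ is additive on $N^+$, and for such $D$ formula \eqref{conj} gives
$$
w_D(n^+(\lambda y_i))=-\beta^+_{w}(\lambda y_i),\qquad\text{where } w=w_D(h(\lambda))\in V_S .
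$$
So $V_+$ is spanned over $k'$ by the $\beta^+_w(y)$ with $w\in V_S$, $y\in\fu$. By \eqref{beta} and the additivity of $\beta_w^+$, the rule $\lambda\mapsto h(\lambda)$, $0\mapsto0$, is then a ring homomorphism $k\to\End_{k'}(V_+)$. This proves the first assertion.

Let $\mathcal A$ be the $k'$-algebra generated by the image of $k$. It is commutative and finite-dimensional. The group $U(k)$ acts trivially on $V_S$, so $\beta^+_w\colon\fu\to V_+$ is equivariant for $w\in V_S$. Hence $V_+$ is a quotient of a finite sum of copies of $\fu\otimes_k\mathcal A$. Therefore $\Hom_k(\fu,V_+)$ is a quotient of a finite sum of copies of $\End_k(\fu)\otimes_k\mathcal A$. Finally, $\mathcal A\otimes_{k'}\Omega$ has a chain of ideals with one-dimensional quotients, and $k$ acts on each quotient through an embedding into~$\Omega$.
\end{proof}

\begin{lemma}\label{sub}
The $U(k)$-module $\fh$ is a subquotient of $\Hom_k(\fu,V_+)\oplus\Hom_k(\fu,V_-)$.
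\end{lemma}

\begin{proof}
Let $W_1\subseteq W$ be the span of all $w_D(\Delta(a))$. It is a submodule. We claim that for each $w\in W_1$ there is a unique $\chi(w)\in\fh$ such that
\begin{equation}\label{chi}
w(\gamma)(x_\gamma)=\chi(w)\,x_\gamma-x_\gamma\,\chi(w)\qquad\text{for all }\gamma\in\Lambda .
\end{equation}
Let $\gamma'=\Delta(a)^{-1}\gamma$. Then $x_\gamma=\rho(a)x_{\gamma'}\rho(a)^{-1}$, and $D_\gamma x_\gamma=D_{\gamma'}x_{\gamma'}=0$ because $1\in\Sigma_0$. So \eqref{chi} holds for $w=w_D(\Delta(a))$ with $\chi(w)=D(\rho(a))\rho(a)^{-1}$, and existence follows by linearity. An element of $\fh$ commuting with all $x_\gamma$ commutes with all $\rho(b)=x_{d(b)}x_1^{-1}$, and so is zero. This gives uniqueness.

Formulas \eqref{equiv} and \eqref{chi} show that $\chi\colon W_1\to\fh$ is equivariant. The group $\rho(U(k))\cong\pi(U(k))$ is uncountable, since $k$ is uncountable and $U$ is unirational. The algebraic closure of $k_0$ is countable. So some $\rho(a)$ has an entry transcendental over $k_0$, and $D(\rho(a))\ne0$ for some~$D$. Thus $\chi\ne0$. As $\fh$ is irreducible, $\chi$ is surjective.

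By \eqref{beta} the map $w\mapsto(\beta_w^+,\beta_w^-)$ is equivariant. It remains to show that $\chi$ vanishes on its kernel in~$W_1$. An element $w$ of this kernel is fixed by $S$, $N^+$ and $N^-$. By Lemma~\ref{unip} it is fixed by $d(b)$ for all $b$ in a noncentral normal subgroup of $U(k)$. For such $b$ we have $w(d(b))=w(1)$. Apply this derivation to $x_{d(b)}=\rho(b)x_1$, using \eqref{chi} for $\gamma=d(b)$ and for $\gamma=1$. We get $\chi(w)\rho(b)=\rho(b)\chi(w)$. These elements $\rho(b)$ are dense in $H$, so $\chi(w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
The $U(k)$-module $\fh\otimes\Omega$ is irreducible. By Lemmas \ref{field} and~\ref{sub} it is a subquotient of $\End_k(\fu)\otimes_{k,\sigma}\Omega$ for some~$\sigma$. The latter is an algebraic representation of ${}^\sigma G$. Since $\sigma(\pi(U(k)))$ is dense in ${}^\sigma G$, all its $U(k)$-submodules are algebraic subrepresentations. Hence there is a homomorphism of algebraic groups $\psi\colon{}^\sigma G\to\GL(\fh\otimes\Omega)$ with $\psi(\sigma(\pi(a)))=\rho(a)$ for all $a\in U(k)$. By density its image is $H_\Omega$. Its kernel is trivial because $G$ is adjoint and simple.
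\end{proof}

\section{Proof of the main theorem.}

\begin{lemma}\label{descent}
Let $G$ and $H$ be arbitrary adjoint absolutely simple groups, and let $\varphi\colon\Gamma\to\Gamma'$ be an isomorphism of large subgroups. Let $\sigma$ embed $k$ into a field $\Omega\supseteq k'$, and let $\psi\colon{}^\sigma G\to H_\Omega$ be an isomorphism. If $\varphi=\psi\sigma$ on a nontrivial normal subgroup $\Gamma_0$ of $\Gamma$, then $\varphi$ is standard.
\end{lemma}

\begin{proof}
For $g\in\Gamma$ the element $\varphi(g)^{-1}\psi(\sigma(g))$ centralizes the dense subgroup $\varphi(\Gamma_0)$, so it is trivial. Thus $\varphi=\psi\sigma$ on $\Gamma$, and
\begin{equation}\label{trace}
\tr\Ad\varphi(g)=\sigma(\tr\Ad g).
\end{equation}

We show that the traces $\tr\Ad g$, $g\in\Gamma$, generate the field~$k$. Since $G_{sc}$ is unirational, there is a nonconstant $f\in k(t)$ whose values at almost all $t\in k$ are such traces. Suppose that they generate a proper subfield. Then two distinct embeddings $\tau_1,\tau_2$ of $k$ into some field agree on this subfield. So $f^{\tau_1}(\tau_1t)=f^{\tau_2}(\tau_2t)$ for almost all $t\in k$. The points $(\tau_1t,\tau_2t)$ form an additive group containing two linearly independent vectors, so they are dense in the plane. This forces $f$ to be constant, a contradiction.

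The same applies to $\Gamma'$, so \eqref{trace} gives $\sigma(k)=k'$. Now $\psi$ maps a dense set of $k'$-points to $k'$-points, and is therefore defined over~$k'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $G$ is isotropic, apply Theorem~\ref{bt} and Lemma~\ref{descent} with $\Gamma_0=G^+$. If $H$ is isotropic, apply them to the inverse isomorphism. If both groups are anisotropic of rank at least $2$, apply Theorem~\ref{tech} and Lemma~\ref{descent} with $\Gamma_0=\pi(U(k))$.

It remains to consider $\varphi\colon G(k)\to H(k')$ when both groups are anisotropic and one of them has rank~$1$. That group is $\SO(Q)$ for an anisotropic ternary quadratic form $Q$, so its group of rational points contains a regular involution. By Lemma~\ref{cent}(a) the same is true of the other group. Three roots $\alpha,\beta,\alpha+\beta$ cannot all take the value $-1$, so the other group also has rank~$1$.

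We finish by a classical argument (cf.~\cite{Di}). The involutions in $\SO(Q)(k)$ correspond to their axes, which are the points of the projective plane over~$k$. Two distinct involutions commute if and only if their axes are orthogonal. Every line is the orthogonal complement of a point, so $\varphi$ induces a collineation that preserves orthogonality. By the fundamental theorem of projective geometry it comes from a semilinear bijection, and this bijection is a similitude of the two forms. So $\varphi$ agrees with a standard isomorphism on involutions. These generate $\SO(Q)(k)$ by the Cartan--Dieudonn\'e theorem.
\end{proof}

\begin{proof}[Proof of the Corollary]
By \eqref{trace}, a standard isomorphism determines its field isomorphism $\sigma$, and by density it then determines~$\psi$. With Theorem~\ref{main} this gives~(1). In (2), the Keisler--Shelah theorem gives isomorphic ultrapowers $G(k^{\cU})\cong H(k'^{\,\cU})$. By Theorem~\ref{main} the fields $k^{\cU}$ and $k'^{\,\cU}$ are isomorphic, and the two groups become isomorphic over them.
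\end{proof}

\end{document}
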